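\documentclass[letterpaper,DIV=13]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\s}{\mathrm s}
\newcommand{\ux}{\mathbf e_1}
\newcommand{\tH}{\widetilde H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Dimerization and the mod 4 rule in square-lattice $SU(n)$ antiferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spin-$S$ chain with the singlet-projection interaction is known to dimerize for all $S>1/2$. We extend this symmetry breaking to two dimensions and to general representations. Let the two sublattices of $\Z^2$ carry conjugate representations of $SU(n)$, given by any fixed Young diagram with $m$ boxes. For large $n$, the nearest-neighbor antiferromagnet has at least four ground-states if $m$ is odd, and at least two if $m\equiv2\pmod 4$. They are related by lattice rotations, and for odd $m$ they also break translation symmetry. For diagrams with one row these are the numbers predicted by Haldane and by Read and Sachdev. The proof needs no positive loop representation. Its main ingredient is a bound, uniform in $n$, on the slow fluctuations of singlet observables.
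\end{abstract}

\section{Introduction}

This paper is about the spontaneous breaking of lattice symmetries in quantum antiferromagnets. A spin cannot form a singlet with several neighbors at once. On a chain there are two ways of pairing all the spins. Aizenman, Duminil-Copin and Warzel \cite{ADW} proved that for the singlet-projection interaction, at every $S>1/2$, these give rise to two distinct ground-states with exponentially decaying correlations. On the square lattice there are exponentially many pairings. They resonate with each other, and even for large $S$ it is not evident that any pattern is selected.

The question has a long history in physics. From the Berry phases of tunneling events, Haldane \cite{Hal} and Read and Sachdev \cite{RS1,RS2} predicted that a square-lattice $SU(n)$ antiferromagnet without N\'eel order has $4,2,4,1$ ground-states when its spins are symmetric tensors of rank $m\equiv1,2,3,0\pmod4$. Simulations find valence-bond order for $m=1$, $n\ge5$ \cite{HKT,BAMC} and for $m=2$, $n\ge10$, but did not detect it for $m=3$ \cite{OHLK}. The rigorous results on dimerization in \cite{AN,NU,ADW,BMNU,BR1} concern chains. On $\Z^d$, for $m=1$ and large $n$, Bj\"ornberg and Ryan \cite{BR2} proved exponential decay of spin correlations, which does not decide whether a lattice symmetry is broken.

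\subsection{$SU(n)$ invariant antiferromagnets on the square lattice}

Let $E_{ab}$ be the matrix units on $\C^n$, and let $S_{ab}=\sum_{i=1}^mE^{(i)}_{ab}$ act on $(\C^n)^{\otimes m}$. Fix a Young diagram $\lambda$ with $m\le n$ boxes, and a minimal self-adjoint idempotent $\pi$ of type $\lambda$ in the real group algebra of the permutations of the $m$ factors. Its range $V_\lambda$ is the irreducible representation associated with $\lambda$. On the torus $\Lambda_L=(\Z/L\Z)^2$, with $L$ even and a copy of $V_\lambda$ at each site, we consider
\begin{equation}\label{eq:H}
H_\lambda=-\sum_{e}Q_e,\qquad Q_{xy}=\sum_{a,b=1}^nS^x_{ab}S^y_{ab},
\end{equation}
where $e$ runs over nearest-neighbor bonds. Taking the generators to be $S_{ab}$ on even sites and $-S_{ba}$ on odd sites, this is the Heisenberg antiferromagnet with conjugate representations on the two sublattices. For $m=1$ and $n=2S+1$, an on-site unitary on the odd sublattice turns $Q_{xy}$ into $(2S+1)P^{(0)}_{xy}$, the interaction of \cite{ADW}.

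We call $D_e=Q_e/n$ the \emph{dimer number} of $e$, and write $\langle\cdot\rangle$ for the $\beta\to\infty$ limit of the Gibbs state on $\Lambda_L$. Let $\rho$ be the counterclockwise quarter-turn about the origin and $\sigma$ the shift by $(1,1)$. Both preserve the sublattices. The translate of an observable $A$ by $z$ is denoted $A_z$.

\begin{theorem}\label{thm:main}
For every $m\ge1$ there are constants $n_0,L_0$ and a polynomial $\cO$ in finitely many dimer numbers, all depending only on $m$, such that the following holds for every diagram $\lambda$ with $m$ boxes and every $n\ge n_0$.
\begin{enumerate}
\item For all even $L\ge L_0$, the order parameter $\cM_L=4L^{-2}\sum_{z\in2\Lambda_L}\cO_z$ satisfies
\begin{equation}\label{eq:main}
\rho(\cM_L)=i^m\cM_L,\qquad\sigma(\cM_L)=(-1)^m\cM_L,\qquad\langle\cM_L^*\cM_L\rangle\ge\tfrac12 .
\end{equation}
\item If $m$ is odd, the infinite system has at least four distinct $2\Z^2$-periodic ground-states. They are rotations of each other, and none is invariant under $\sigma$.
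\item If $m\equiv2\pmod4$, it has at least two distinct $2\Z^2$-periodic ground-states, which are exchanged by $\rho$.
\end{enumerate}
\end{theorem}

Let us comment on the scope of this statement.
\begin{enumerate}
\item \emph{Representations:} The case $m=1$ carries the symmetry breaking of \cite{ADW} over to $\Z^2$ for large $S$. One-row diagrams give the lower bounds $4,2,4$ of the prediction above. For diagrams with several rows the usual loop expansion has weights of both signs, and the theorem covers these as well.
\item \emph{The restrictions:} If $4\mid m$, one can place $m/4$ singlets on every bond without breaking any symmetry, and \eqref{eq:main} implies no symmetry breaking. Some lower bound on $n$ is expected to be necessary, since for small $n$ there is N\'eel order instead \cite{KLS,HKT,Ch}.
\item \emph{What is not proved:} We give no explicit $n_0$, no upper bound on the number of ground-states, and no spectral gap. The observable $\cO$ involves many bonds, and we do not show that the energy of a single bond oscillates.
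\end{enumerate}

\subsection{Conventions and plan of the proof}

Throughout, $L\ge16$ and $n$ exceeds a constant depending on $m$. Constants $C$ never depend on $n$ or $L$. We write $O(a)$ for an operator of norm at most $Ca$.

In Section~\ref{sec:dimer} we extend $H_\lambda$ to an operator $H$ with the same ground-states. Let $E_0$ be its lowest eigenvalue, $\tH=H-E_0\ge0$, and $\Pi_\tau$ the spectral projection of $\tH$ onto $[0,1/\tau]$. Uniqueness of the finite-volume ground-state is not needed. We let $\Omega$ be the ground-state projection, normalized as a vector in the Hilbert--Schmidt space, on which operators act by left multiplication. Then $\langle A\rangle=\langle\Omega,A\Omega\rangle$. Lattice symmetries act by conjugation, as unitaries which fix $\Omega$ and commute with $\tH$.

As $n\to\infty$ the $D_e$ become the occupation numbers of a dimer covering \cite{RS1,RK}, which has a height function. We show that its fluctuations are bounded. Its mean modulo $1$ is then an order parameter, much as in the one-dimensional argument of \cite{AGL}. Both the bounded fluctuations and the return to finite $n$ rest on Theorem~\ref{thm:stiff}, which is proved by reflection positivity \cite{DLS,FILS}. High energies are handled by the double-commutator sum rule, as in \cite{DLS,KLS}.

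\section{Functional integral representation across a reflection plane}\label{sec:RP}

Consider, more generally, Hamiltonians $\sum_xW^x-\sum_{xy}\sum_{a,b}S^x_{ab}S^y_{ab}$ in which each site has its own \emph{type}. A type is a finite-dimensional space with real matrices $W=W^T$ and $S_{ab}=S_{ba}^T$.

A line bisecting a column or a row of bonds, together with its antipode, is called a \emph{plane}. It cuts the torus into a left and a right half. A \emph{link} is a quadruple $(t,e,a,b)$ with $t\in[0,\beta]$ and $e$ a bond crossing the plane. For a finite set $\xi$ of links, let $\Psi_{\rm left}(\xi)$ be the trace of the imaginary-time evolution of the left half over $[0,\beta]$, with $S^x_{ab}$ inserted at time $t$ for each link, $x$ being the left endpoint of $e$. Define $\Psi_{\rm right}$ likewise. These amplitudes are real, and the Dyson expansion in the crossing bonds reads
\begin{equation}\label{eq:dyson}
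\tr\ee^{-\beta H}=\int\Psi_{\rm left}(\xi)\,\Psi_{\rm right}(\xi)\,d\xi .
\end{equation}
Here $d\xi$ sums over the number of links and their labels, and integrates over their ordered times.

By the Cauchy--Schwarz inequality, the partition function of an assignment of types is at most the geometric mean of those of its two mirror-symmetrized versions. The chessboard estimate \cite[Section~4]{FILS} states that this property, for all planes, bounds the partition function by the geometric mean over $x$ of the partition functions in which every site has the type of $x$. Letting $\beta\to\infty$, the ground-state energies satisfy
\begin{equation}\label{eq:chess}
\cE\big((\alpha_x)_{x\in\Lambda_L}\big)\ \ge\ L^{-2}\sum_{x\in\Lambda_L}\cE(\text{all sites of type }\alpha_x).
\end{equation}

\section{The dimer structure at low energy}\label{sec:dimer}

\subsection{An enlarged system}

Give each site the whole space $(\C^n)^{\otimes m}$, and call its $m$ factors \emph{legs}. Let $\cG$ be the graph in which each leg is joined to all legs of the neighboring sites. For any two copies $u,v$ of $\C^n$ set
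\[
Q_{uv}=\sum_{a,b}E^u_{ab}E^v_{ab}=nP_{uv},\qquad P_{uv}=|\s_{uv}\rangle\langle\s_{uv}|,\qquad\s=n^{-1/2}\sum_a|a,a\rangle .
\]
Thus $D_{xy}=\sum_{u\in x,\,v\in y}P_{uv}$. For distinct edges $f,g$ with a common endpoint,
\begin{equation}\label{eq:TL}
P_fP_gP_f=n^{-2}P_f,\qquad\text{hence}\qquad\|Q_gP_f\|=1 .
\end{equation}

Let $\cG'$ be a simple graph of degree at most $4m+1$, whose vertices are the legs and possibly some auxiliary copies of $\C^n$. For a constant $U\ge0$ let
\[
H(\cG')=U\sum_x(1-\pi_x)-\sum_{f\in\cG'}Q_f,\qquad H=H(\cG),
\]
and let $\cE(\cG')$ be the lowest eigenvalue of $H(\cG')$. Although the interaction terms have norm $n$, \eqref{eq:TL} gives
\begin{equation}\label{eq:comm}
\|[H(\cG'),P_f]\|\le C\qquad(f\in\cG').
\end{equation}

\begin{lem}\label{lem:match}
Let $\mathcal B$ be a set of edges of $\cG'$. For a matching $\mathcal N\subset\mathcal B$, obtain $\cG'_{\mathcal N}$ by deleting $\mathcal B$ and all edges touching $\mathcal N$. Then, with $C=C(m,U)$,
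\[
\cE(\cG')\ge\min_{\mathcal N}\big[\cE(\cG'_{\mathcal N})-n|\mathcal N|\big]-C|\mathcal B| .
\]
\end{lem}

\begin{proof}
By induction it suffices to treat $\mathcal B=\{f\}$. By \eqref{eq:comm}, the blocks of $H(\cG')$ which are off-diagonal with respect to $P_f$ are $O(1)$. On the range of $1-P_f$ the term $Q_f$ vanishes. On the range of $P_f$ it equals $n$, and each adjacent $Q_g$ compresses to $1/n$.
\end{proof}

For a set $X$ of legs, let $\cG-X$ be $\cG$ with all edges at $X$ deleted.

\begin{lem}\label{lem:holes}
There is $U=U(m)$ for which $H$ and $H_\lambda$ have the same ground-states and the same ground-state energy $E_0$. Moreover,
\begin{equation}\label{eq:holes}
\cE(\cG-X)\ge E_0+|X|\,(n/2-C).
\end{equation}
\end{lem}

\begin{proof}
Let $E_\lambda$ be the ground-state energy of $H_\lambda$. Cover the torus by disjoint bonds, and place on each the normalized vector $\sum_jv_j\otimes v_j$, with $(v_j)$ a real orthonormal basis of $V_\lambda$. On this vector $Q_e$ acts as $\sum S_{ab}S_{ba}$. That operator is $mn$ plus a sum of $m(m-1)$ transpositions, so it is at least $mn-m^2$. On the remaining bonds the expectation of $Q_e$ is a sum of squares. Hence $E_\lambda\le-(mn-m^2)L^2/2$.

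Lemma~\ref{lem:match}, applied with $U=0$ to all edges, shows that a homogeneous system in which $j$ legs per site interact has energy at least $-(jn/2+C_0)L^2$, where $C_0=C_0(m)$. Adding the nonnegative term $U\sum(1-\pi_x)$ preserves this bound.

The projections $\pi_x$ commute with $H$. Consider the sector in which $\pi_x=0$ at exactly $N$ sites. By \eqref{eq:chess} its energy is at least $E_\lambda+N(U-C_0-m^2/2)$. So $U=C_0+m^2$ gives the first claim. Finally, apply \eqref{eq:chess} with the type of a site specifying its deleted legs. A site with $j\ge1$ deleted legs raises the bound by at least $jn/2-C_0-m^2/2$.
\end{proof}

\subsection{Two consequences}

From now on $U$ is fixed. Let $G_x=\sum_{e\ni x}D_e$, and for a leg $u$ let $G_u=\sum_{f\in\cG,\,f\ni u}P_f$.

\begin{cor}\label{cor:energy}
\begin{enumerate}
\item For every leg $u$ and vector $\psi$, $\ \|(G_u-1)\psi\|\le Cn^{-1}(\|\tH\psi\|+\|\psi\|)$. The same bound holds for $G_x-m$.
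\item If $\cG'$ arises from $\cG$ by attaching $j\le4$ auxiliary vertices, then $H(\cG')-E_0+jn/2\ge-C$.
\end{enumerate}
\end{cor}

\begin{proof}
1. By \eqref{eq:holes}, $\tH+nG_u=H(\cG-\{u\})-E_0\ge n/4$. Apply this operator to $(G_u-1)\psi$. The bound follows from \eqref{eq:comm} and from $nG_u(G_u-1)=O(1)$, which is a consequence of \eqref{eq:TL}.

2. Apply Lemma~\ref{lem:match} to the new edges. If a matching $\mathcal N$ of these covers the set $X$ of legs, then $2|\mathcal N|\le|X|+j$. Now use \eqref{eq:holes}.
\end{proof}

\section{The stiffness of slow modes}\label{sec:stiff}

\subsection{Results}

A \emph{column polynomial} on a given column of sites is a real linear combination of symmetrized products $A_1\cdots A_k+A_k\cdots A_1$. Each letter $A_i$ is either $1$ or $D_e$, for a bond $e$ with an endpoint in that column. By padding with $1$'s we may take all products to have the same length $k$.

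Fix $\ell\in(0,1]$, let $\phi$ be the uniform probability density on $[\ell/3,2\ell/3]$, and put
\[
\widehat A=\int\phi(t)\,\ee^{-(\ell-t)\tH}A\,\ee^{-t\tH}\,dt .
\]
For a column polynomial $O$, define $\widehat O$ by replacing each letter $A_i$ with $\widehat A_i$. This operator is real and self-adjoint. By \eqref{eq:comm} and Duhamel's formula,
\begin{equation}\label{eq:smear}
\|(\widehat O-O)\Omega\|\le C_O\,\ell .
\end{equation}

\begin{theorem}\label{thm:stiff}
Let $\tau\ge1$ and let $r$ be an integer with $1\le r\le L/4$. For every column polynomial $O$ and every vertical bond $e$,
\begin{align}
\big\|\Pi_\tau\,(\widehat O-\widehat O_{2r\ux})\,\Omega\big\|^2&\le C_{O,\ell}\;r\,\tau^{-3/5},\label{eq:stiff1}\\
\Big\|\Pi_\tau\sum_{j=0}^{r-1}\big(D_{e+2j\ux}-D_{e+(2j+1)\ux}\big)\Omega\Big\|^2&\le C\,r\,\tau^{-3/5}.\label{eq:stiff2}
\end{align}
The same holds with rows in place of columns. The constants do not depend on $n$ or $L$.
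\end{theorem}

Any exponent larger than $1/2$ would suffice for our purpose. The idea is to construct an operation on the left amplitude whose effect is that of an observable on the \emph{right} side of the plane. Reflection positivity then forces this observable and its mirror image to agree on long time scales. In the rest of this section constants may depend on $O$ and $\ell$.

\subsection{Operations on the half-space amplitude}

Let $\theta$ be the reflection in the plane between columns $0$ and $1$, with column $0$ on the left. Both amplitudes in \eqref{eq:dyson} are now the same function $\Psi$. Divide time into \emph{slots} of length $\ell$. Within a slot, with time measured from its beginning, we allow three kinds of \emph{elementary operations} on $\Psi$.
\begin{enumerate}
\item[(a)] \emph{Insertion} of $1$, or of $D_e$ with $e$ inside the left half, at a time with density $\phi$.
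\item[(b)] \emph{Multiplication} by $n^{-1}\sum\phi(t)$, the sum running over the links on a given crossing bond $e$.
\item[(c)] A \emph{probe} $\Psi(\xi)\mapsto\sum_{\xi'\subset\xi}g(\xi')\Psi(\xi\setminus\xi')$. It is built from two auxiliary spins $y,y'$ and a bounded real function $\kappa$ on $[0,\ell/3]$. For a set $\xi'$ of links in the slot, with times $t_1<\dots<t_j$,
\[
g(\xi')=\phi(t_j)\,\kappa(t_j-t_1)\,\ee^{-\nu(t_j-t_1)}\,\langle\s_{yy'}|E^{y_j}_{a_jb_j}\cdots E^{y_1}_{a_1b_1}|\s_{yy'}\rangle
\]
in the cases listed next, and $g=0$ otherwise.
\begin{itemize}
\item For the \emph{site probe} at a site $x$ of column $1$: $\nu=0$, $j=2$, both links lie on the crossing bond at $x$, and $y_1=y_2=y$.
\item For the \emph{bond probe} at a vertical bond $xx'$ of column $1$: $\nu=n$ and $j\ge2$. Each link lies on the crossing bond at $x$, in which case $y_i=y$, or on the one at $x'$, in which case $y_i=y'$. The first link is of the former kind and the last of the latter.
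\end{itemize}
\end{enumerate}
A \emph{left functional} $F$ is a real linear combination of products of elementary operations in distinct slots. The bilinear form
\begin{equation}\label{eq:form}
\langle F\,\theta F'\rangle:=\lim_{\beta\to\infty}\frac{1}{\tr\ee^{-\beta H}}\int(F\Psi)(\xi)\,(F'\Psi)(\xi)\,d\xi
\end{equation}
is positive semidefinite.

Resumming the absolutely convergent Dyson series writes \eqref{eq:form} as the ground-state expectation of a product of operators, one for each slot. An unused slot contributes $\ee^{-\ell\tH}$. If only $F$ acts in a slot, we call the resulting operator the \emph{effect} of its operation. If only $F'$ acts, one gets the mirror image of the effect. If $F$ and $F'$ apply the same operation, we call the operator its \emph{double}.

The \emph{weight} of an elementary operation is the square root of the norm of its double. Weights are multiplied over slots, and added with the absolute values of the coefficients over linear combinations. By the triangle inequality,
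\begin{equation}\label{eq:weight}
\langle F\,\theta F\rangle\le\operatorname{weight}(F)^2 .
\end{equation}

Operations (a) and (b) have effect $\widehat1$ or $\widehat D_e$, and weight at most $C$. For (b), the double consists of two insertions of $D_e$, plus one insertion with density $\phi^2/n$ from a link counted twice.

To describe the effect of a probe, let $J\psi=\psi\otimes\s_{yy'}$. For any spin $u\ne y,y'$ one has $J^*Q_{uy}J=1/n$, so $Q_{uy}J$ is an isometry. Put $K=\sum_{u\in x}Q_{uy}J$ and $K'=\sum_{v\in x'}Q_{vy'}J$. The effect is
\begin{equation}\label{eq:effect}
\iint\phi(t)\kappa(s)\,\ee^{-(\ell-t)\tH}\,\mathsf G(s)\,\ee^{-(t-s)\tH}\,ds\,dt .
\end{equation}
Here $\mathsf G(s)=K^*\ee^{-s\tH}K$ for the site probe. For the bond probe the intermediate links exponentiate, and
\[
\mathsf G(s)=K'^*\ee^{-sH'}K,\qquad H'=\tH+n-\sum_{u\in x}Q_{uy}-\sum_{v\in x'}Q_{vy'}\ \ge\ -C,
\]
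the last bound being Corollary~\ref{cor:energy}.

\begin{lem}\label{lem:weight}
A probe has weight at most $C\|\kappa\|_2$.
\end{lem}

\begin{proof}
The double involves the probe and its mirror image, whose auxiliary spins we call $\bar y,\bar y'$. On each side, a link is attached either to the physical spins or to the probe. Call the first and last link of a probe \emph{terminal}. Zero, one or two of the terminal links of the probe can also be terminal for its mirror image. Fix this pattern of coincidences and the terminal times, and resum all other links.

Between terminal times we obtain a semigroup. Its generator is $\tH$ or, while bond probes are running, $H(\cG')-E_0+jn/2$ for a graph with $j\in\{2,4\}$ auxiliary vertices. For $j=4$ this graph includes the edges $y\bar y$ and $y'\bar y'$. By Corollary~\ref{cor:energy} all these factors are $O(1)$.

At a terminal time we obtain a sum of at most $m+1$ operators. Up to adjoints and renaming of the spins, each is of the form $Q_{uy}J$, $\ Q_{y\bar y}J\bar J$ or $\bar J^*Q_{y\bar y}J$, where $\bar J$ creates the mirror pair. Each has norm at most $1$.

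It remains to integrate two copies of $|\phi(t)\kappa(t-t')|$ over the terminal times, with zero, one or two pairs of variables identified. Since $\ell\le1$, the Cauchy--Schwarz inequality bounds each such integral by $\|\phi\|_2^2\|\kappa\|_2^2$.
\end{proof}

\subsection{Proofs}

\begin{lem}\label{lem:read}
Let $e$ be a bond with an endpoint in column $1$, and let $\mu\in(0,1]$. There is a linear combination of elementary operations in one slot with effect $\widehat D_e+O(\mu)$ and weight at most $C\mu^{-5/8}$.
\end{lem}

\begin{proof}
If $e$ crosses the plane, use (b). Two cases remain.

\emph{A vertical bond $e=xx'$.} Fix legs $u\in x$ and $v\in x'$, and write $K_u=Q_{uy}J$ and $K'_v=Q_{vy'}J$. Direct computation gives
\[
K_v'^*K_u=P_{uv},\qquad K_0:=P_{vy'}K_u=|\s_{uy}\otimes\s_{vy'}\rangle\langle\s_{uv}| .
\]
We claim that $H'K_0-K_0\tH=O(1)$. Terms of the Hamiltonians which avoid $u,v,y,y'$ commute with $K_0$, and the on-site terms at $x,x'$ are bounded. We have
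\[
(n-Q_{uy}-Q_{vy'})K_0=-nK_0=-K_0Q_{uv},
\]
so these contributions cancel. Each remaining term is $O(1)$ by \eqref{eq:TL}, which proves the claim.

Now use $K'_v=P_{vy'}K'_v$, then \eqref{eq:comm} for $[H',P_{vy'}]$, and then the claim. Since $H'\ge-C$, Duhamel's formula gives, for $s\le1$,
\[
K_v'^*\ee^{-sH'}K_u=K_v'^*\ee^{-sH'}K_0+O(s)=K_v'^*K_0\,\ee^{-s\tH}+O(s)=P_{uv}\,\ee^{-s\tH}+O(s).
\]
Summing over $u,v$ yields $\mathsf G(s)=D_e\ee^{-s\tH}+O(s)$. Let $\kappa$ be the uniform density on $[0,\mu\ell/3]$. By \eqref{eq:effect} and Lemma~\ref{lem:weight}, the bond probe has effect $\widehat D_e+O(\mu)$ and weight at most $C\mu^{-1/2}$.

\emph{The bond from a site $x$ of column $1$ to column $2$.} Its dimer number is $G_x$ minus three dimer numbers which have already been treated. It therefore suffices to produce $\widehat G_x$. If $\mu\ge1/n$, Corollary~\ref{cor:energy} gives $\widehat G_x=m\widehat1+O(\mu)$.

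If $\mu<1/n$ we use the site probe. For an operator $A$ on the physical spins, $K^*AK=n^{-1}\sum S^x_{ba}AS^x_{ab}$. The commutation relations give $\sum_{a,b}S_{ba}[S_{cd},S_{ab}]=m\delta_{cd}-nS_{cd}$, and $K$ commutes with the on-site terms. Hence
\[
K^*[H,K]=nG_x-4m^2/n .
\]
Choose a bounded function $\kappa_0$ on $[0,1]$ with $\int\kappa_0(s)s^j\,ds=-\delta_{j1}$ for $0\le j\le12$, and set
\[
\kappa(s)=\frac{\kappa_0(s/\delta)}{n\delta^2},\qquad\delta=\frac{\ell\mu^{1/12}}{3n}.
\]
In \eqref{eq:effect}, expand $\ee^{-s\tH}K\ee^{s\tH}$ in $s$ through order $12$. Only the first-order term survives the integration against $\kappa$, and it contributes $\widehat G_x-4m^2n^{-2}\,\widehat1$. The remainder is an average of $\ee^{-s'\tH}(\ad_H^{13}K)\ee^{s'\tH}$ over $s'\le s$, times $-s^{13}/13!$. It is followed by $\ee^{-t\tH}$ with $t\ge s$, and $\|\ad_H^{13}K\|\le Cn^{13}$ by locality. Its contribution is thus $O((n\delta)^{12})=O(\mu)$. Finally,
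\[
\|\kappa\|_2^2\le Cn^{-2}\delta^{-3}\le Cn\mu^{-1/4}\le C\mu^{-5/4}.\qedhere
\]
\end{proof}

Group the slots into \emph{blocks} of $k$ slots, of duration $T=k\ell$. For $M\ge2$ put
\[
\Gamma_M=\frac1{M^2}\sum_{\substack{p,p'=1\\p\ne p'}}^M\ee^{-(|p-p'|-1)T\tH},\qquad\|A\|_M^2=\langle A\Omega,\Gamma_MA\Omega\rangle .
\]
Then $0\le\Gamma_M\le1$, and $\Pi_\tau\le C\Gamma_M$ for $M=\lceil\tau\rceil+1$.

\begin{lem}\label{lem:odd}
If $O$ is a column polynomial on column $0$ or $1$, then $\|\widehat O-\theta\widehat O\|_M^2\le CM^{-3/5}$.
\end{lem}

\begin{proof}
By symmetry let $O$ live on column $1$. We approximate each product in $O$ by Smolyak's sparse-grid construction \cite{Sm}. For its $i$th letter, let $R_i^l$ be the combination of Lemma~\ref{lem:read} at $\mu=2^{-l}$, placed in the corresponding slot of a block. For the letter $1$ use (a). Let $\Delta_i^l=R_i^l-R_i^{l-1}$, with $R_i^{-1}=0$. The effect of $\Delta_i^l$ is $O(2^{-l})$, its weight is at most $C2^{5l/8}$, and the effects sum over $l$ to $\widehat A_i$.

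For $N\ge1$, replace the product by $\sum_{l_1+\dots+l_k\le N}\prod_i\Delta_i^{l_i}$. This gives a left functional $R$ with effect $\widehat O+\mathsf D$, where
\[
\epsilon:=\|\mathsf D\|\le CN^k2^{-N},\qquad\operatorname{weight}(R)\le CN^k2^{5N/8}.
\]
The mirror image $\theta O$ lives on column $0$, so it defines a left functional through (a) and (b). Let $F=\theta O-R$ and $\mathsf d=\widehat O-\theta\widehat O$. The effect of $F$ is $-(\mathsf d+\mathsf D)$, and its mirror image is $\mathsf d-\theta\mathsf D$.

Apply the positivity of \eqref{eq:form} to the average of the copies of $F$ in $M$ consecutive blocks. Separating equal and unequal blocks, and using the invariance of the state under $\theta$, we get
\[
0\le M^{-1}\langle F\,\theta F\rangle-\big\langle(\mathsf d-\theta\mathsf D)\,\Gamma_M\,(\mathsf d+\mathsf D)\big\rangle .
\]
Since $\mathsf d$ is self-adjoint, the last expectation is at least $\|\mathsf d\|_M^2-2\epsilon\|\mathsf d\|_M-\epsilon^2$. Together with \eqref{eq:weight},
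\[
\|\mathsf d\|_M^2\le CN^{2k}\big(2^{-2N}+2^{5N/4}/M\big).
\]
Choose $2^N\asymp M^{4/13}$ and note that $8/13>3/5$.
\end{proof}

The passage from one step to $r$ steps is the reflection-positive form of the Markov type inequality for reversible chains \cite{Ball}.

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
Let $M=\lceil\tau\rceil+1$, and let $\theta_j$ be the reflection in the plane between columns $j$ and $j+1$. Take $O$ on column $0$, and let $\bar O$ be the left functional obtained by averaging it over $M$ consecutive blocks. Put $c(j)=\langle\bar O\,\theta_j\bar O\rangle$. For $j\ge1$ the two observables share no bond, so this is an ordinary time-ordered correlation. Positivity of \eqref{eq:form} for $\theta_j$ and $\bar O-\bar O_{-2\ux}$ gives
\[
c(j)-2c(j+1)+c(j+2)\ge0\qquad(0\le j\le r-2).
\]
Hence $c(0)-c(r)\le r\,(c(0)-c(1))$.

Pairs of equal blocks contribute at most $C/M$ to $|c(j)|$. Therefore
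\[
a(j):=\|\widehat O-\theta_j\widehat O\|_M^2=2\|\widehat O\|_M^2-2c(j)+O(1/M),
\]
and it follows that $a(r)\le r\,a(1)+Cr/M$. In the sequence $O$, $\theta_0O$, $O_{2\ux}$, $\theta_1O$, consecutive terms are mirror images on adjacent columns. So $a(1)\le CM^{-3/5}$ by Lemma~\ref{lem:odd}. The same lemma compares $\theta_rO$ with $O_{2r\ux}$, which proves \eqref{eq:stiff1}.

For \eqref{eq:stiff2} take $k=\ell=1$, $e$ in column $0$, and $d=D_e-D_{e+\ux}$. The correlation of the averages of $d$ and $d_{2j\ux}$ over $M$ slots is
\[
b(j)=\langle d\,\Omega,\,g(\tH)\,d_{2j\ux}\Omega\rangle,\qquad g(E)=\iint\phi_M(t)\phi_M(t')\,\ee^{-E|t-t'|}\,dt\,dt',
\]
where $\phi_M$ is the average of the $M$ shifted copies of $\phi$. For $1\le j<r$, the observable $d$ lies to the left of the plane of $\theta_j$, and $\theta_jd=-d_{2j\ux}$. Hence $b(j)\le0$. By Lemma~\ref{lem:odd}, $b(0)\le\|\widehat d\|_M^2+C/M\le CM^{-3/5}$. Thus $\sum_{j,j'<r}b(|j-j'|)\le CrM^{-3/5}$. Since $\Pi_\tau\le Cg(\tH)$, this gives \eqref{eq:stiff2}.
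\end{proof}

\section{Proofs of symmetry breaking}

\subsection{Bounded fluctuations of the height function}

Consider a sequence with $n\to\infty$ and $L\to\infty$. Along a subsequence, the expectations of all monomials in the projections $P_f$ converge. By \eqref{eq:TL} these projections commute in the limit, and by Corollary~\ref{cor:energy} exactly one of them equals $1$ at each leg. The limit is therefore a probability measure, with expectation $\E$, under which
\[
D_e\in\{0,\dots,m\},\qquad\sum_{e\ni x}D_e=m .
\]
We call any such measure a \emph{dimer limit}.

Define the \emph{height function} $h$ on the faces of $\Z^2$ as follows. It vanishes on $p_0=[0,1]^2$, and it increases by $D_e-m/4$ when one crosses $e$ with its even endpoint on the left. The constraint at each site makes this consistent. We write $h(f)=\sum_pf(p)h(p)$, and $h(B)$ for the average of $h$ over the faces of a rectangle $B$.

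\begin{lem}\label{lem:var}
Let $f$ be a convex combination of functions $\delta_p-\delta_{p'}$ with $p-p'\in2\Z^2$ and $|p-p'|\le r$, where $r\ge1$. If $\|f\|_2^2\le1/a$ with $a\ge1$, then in every dimer limit
\[
\E\,h(f)^2\le C\,(r^5/a^3)^{1/8},\qquad C=C(m).
\]
\end{lem}

\begin{proof}
Join each pair $p,p'$ by a horizontal and a vertical segment. Both have even length, so the constants $m/4$ cancel and $h(f)=\sum_e\varphi_eD_e$. Let $X$ be the operator given by the same formula. By \eqref{eq:stiff2} and the triangle inequality, for large $L$ and any $\tau\ge1$,
\begin{equation}\label{eq:split}
\langle X^2\rangle\le Cr\tau^{-3/5}+\tau\langle X\tH X\rangle .
\end{equation}

All matrices are real, so $\langle D_e\tH D_{e'}\rangle=\frac12\langle[D_e,[H,D_{e'}]]\rangle$. By \eqref{eq:comm} this kernel has uniformly bounded entries and range. Let $b(e,e')$ be a subsequential limit. It is translation invariant and positive semidefinite. By Corollary~\ref{cor:energy},
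\[
\sum_{e\ni x}b(e,e')=\lim\langle(G_x-m)[H,D_{e'}]\rangle=0 .
\]
Its Fourier transform $\hat b(q)$ is thus a positive semidefinite $2\times2$ matrix of trigonometric polynomials, and it annihilates $\gamma(q)=(1+\ee^{iq_1},1+\ee^{iq_2})$.

Approaching $(\pi,\pi)$ along the two axis directions shows that $\hat b(\pi,\pi)=0$. As $\tr\hat b\ge0$ has bounded second derivatives, $\tr\hat b\le C|\gamma|^2$. Splitting $\varphi$ into its horizontal and vertical components, we obtain
\[
\hat\varphi^*\hat b\,\hat\varphi=\frac{\tr\hat b}{|\gamma|^2}\,|\gamma_2\hat\varphi_1-\gamma_1\hat\varphi_2|^2\le C\,|\gamma_2\hat\varphi_1-\gamma_1\hat\varphi_2|^2 .
\]
The expression $\gamma_2\hat\varphi_1-\gamma_1\hat\varphi_2$ is the Fourier transform of the alternating sum of $\varphi$ around a face $p$. That sum equals $\pm f(p)$, as one checks on a single height increment. Hence $\sum\varphi_e\varphi_{e'}b(e,e')\le C/a$. Insert this in \eqref{eq:split} and take $\tau=(ra)^{5/8}$.
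\end{proof}

Let $B_{w,R}=[-w,w]\times[-R,R]$.

\begin{cor}\label{cor:mean}
In every dimer limit there is a random variable $\bar h$ with the following property. If $R$ is a power of $2$ and $B$ is any translate of $B_{1,R}$ or $B_{R,1}$, then
\[
\|h(B)-\bar h\|_{L^2}\le CR^{-1/16},\qquad C=C(m).
\]
\end{cor}

\begin{proof}
A rectangle with even sides contains equally many faces from each of the four classes modulo $2\Z^2$. Lemma~\ref{lem:var} therefore applies to differences of averages over such rectangles. It gives $\|h(B_{R,R})-h(B_{2R,2R})\|_{L^2}\le CR^{-1/16}$, so these averages converge to some $\bar h$. It also shows that translating the squares does not change the limit.

For $w\le R$, couple the faces of $B_{w,R}$ and $B_{2w,R}$ row by row. Then $r\le4w$ and $a\ge wR$, so
\[
\|h(B_{w,R})-h(B_{2w,R})\|_{L^2}\le C(w^2/R^3)^{1/16}.
\]
Sum over the dyadic $w<R$. Translated and rotated rectangles are treated in the same way.
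\end{proof}

Modulo $1$ the height is deterministic. It is $2\Z^2$-periodic, and it drops by $m/4$ with each counterclockwise step around the origin. Let $\mathsf S$ be the group generated by $\rho$, $\sigma$ and $2\Z^2$, and put
\[
\Phi=\ee^{2\pi i\bar h}.
\]
Since $\sigma p_0\equiv\rho^2p_0$ modulo $2\Z^2$,
\begin{equation}\label{eq:char}
\ee^{2\pi i(\bar h-h(gp_0))}=\chi(g)\,\Phi\qquad(g\in\mathsf S),
\end{equation}
where $\chi$ is the character with $\chi(\rho)=i^m$, $\chi(\sigma)=(-1)^m$ and $\chi=1$ on $2\Z^2$.

\subsection{Long-range order at finite $n$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
1. Let $\epsilon=1/40$. Using paths inside $B_{1,R}$, write $\exp\big(2\pi i\,(h(B_{1,R})-h(p_0))\big)$ as a function of finitely many dimer numbers. All the bonds involved touch column $0$. By interpolation on $\{0,\dots,m\}$ this function is a polynomial. Symmetrizing its monomials gives an operator $O$ whose real and imaginary parts are column polynomials. In the same way, $B_{R,1}$ gives an operator $O'$ associated with row $0$.

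Elements of $\mathsf S$ preserve the orientation and the sublattices, and hence the rule defining $h$. By Corollary~\ref{cor:mean} and \eqref{eq:char}, we can fix $R=R(m)$ so that in every dimer limit
\begin{equation}\label{eq:close}
\|g(O)-\chi(g)\Phi\|_{L^2}\le\epsilon\quad(g\in\mathsf S),\qquad\|O'-\Phi\|_{L^2}\le\epsilon .
\end{equation}

Return to finite $n$ and $L$. Let $\mathsf P(\cdot)$ be the joint spectral projections of $\tH$, with eigenvalue $E$, and of the translations by $2z$, with eigenvalues $\ee^{iq\cdot z}$. Here $q\in(4\pi/L)\Z^2\cap(-\pi,\pi]^2$, and $|q|=\max(|q_1|,|q_2|)$. We claim that there is $\eta>0$, independent of $n$ and $L$, such that
\begin{equation}\label{eq:noescape}
\|\mathsf P(0<|q|\le\eta)\,O\Omega\|\le\|(O-O')\Omega\|+\epsilon .
\end{equation}
Split the region $0<|q|\le\eta$ into three parts.

\emph{The part where $E>|q|^{9/5}$.} Let $O(q)=4L^{-2}\sum_z\ee^{-iq\cdot z}O_{2z}$, so that $O(q)\Omega$ is the component of $O\Omega$ of momentum $q$. By \eqref{eq:comm} and locality,
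\[
\langle O(q)^*\tH O(q)\rangle\le\langle[O(q)^*,[H,O(q)]]\rangle\le CL^{-2}.
\]
The squared norm of this part is therefore at most $CL^{-2}\sum_{0<|q|\le\eta}|q|^{-9/5}\le C\eta^{1/5}$.

\emph{The part where $E\le|q|^{9/5}$ and $|q_1|=|q|$.} Replace $O$ by $\widehat O$, at the cost $C\ell$ given by \eqref{eq:smear}. On the shell $2^{-j-1}<|q|\le2^{-j}$, apply \eqref{eq:stiff1} with $r=2^j$ and $\tau=2^{9j/5}$. If the shell is not empty, then $r\le L/4$, and $|1-\ee^{irq_1}|$ is bounded below on it. Its contribution to the squared norm is at most $C_\ell\,2^{j}2^{-27j/25}$. The shells together contribute at most $C_\ell\,\eta^{2/25}$.

\emph{The part where $E\le|q|^{9/5}$ and $|q_1|<|q|$.} Replace $O$ by $O'$, at the cost $\|(O-O')\Omega\|$. Then repeat the preceding argument with rows.

Choosing first $\ell$ and then $\eta$ small proves \eqref{eq:noescape}.

Next fix a box $Z\subset\Z^2$ so large that $\big||Z|^{-1}\sum_{z\in Z}\ee^{iq\cdot z}\big|\le1/2$ whenever $|q|>\eta$. Then
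\begin{equation}\label{eq:far}
\|\mathsf P(|q|>\eta)\,O\Omega\|\le2\max_{z\in Z}\|(O-O_{2z})\Omega\| .
\end{equation}
The right sides of \eqref{eq:noescape} and \eqref{eq:far} involve only finitely many fixed local observables. Along any sequence converging to a dimer limit, \eqref{eq:close} therefore gives
\begin{equation}\label{eq:seven}
\limsup\|\mathsf P(q\ne0)\,O\Omega\|\le3\epsilon+4\epsilon .
\end{equation}

Now define
\[
\cO=\frac18\sum_{a=0}^3\sum_{b=0}^1\overline{\chi(\rho^a\sigma^b)}\;\rho^a\sigma^b(O).
\]
The eight elements $\rho^a\sigma^b$ represent $\mathsf S/2\Z^2$, so $\cM_L$ has the covariance stated in \eqref{eq:main}. They act by unitaries which commute with $\mathsf P(q=0)$, so \eqref{eq:seven} also holds for $\cO$. By \eqref{eq:close} and $|\Phi|=1$, $\lim\|\cO\Omega\|\ge1-\epsilon$. Since $\cM_L\Omega=\mathsf P(q=0)\cO\Omega$,
\[
\liminf\|\cM_L\Omega\|\ge1-8\epsilon=4/5 .
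\]
If no $n_0,L_0$ existed, there would be a sequence with $n,L\to\infty$ and $\|\cM_L\Omega\|^2<1/2$. A subsequence converging to a dimer limit would contradict the last bound.

2.\ and 3. Fix $n\ge n_0$, and let $\omega$ be a limit point of the torus states as $L\to\infty$. It is a translation invariant ground-state. For a box $Z$ let $\cO_Z=|Z|^{-1}\sum_{z\in Z}\cO_{2z}$. On the torus $\mathsf P(q=0)\cO_Z\Omega=\cM_L\Omega$, and therefore $\omega(\cO_Z^*\cO_Z)\ge1/2$ for every $Z$.

Decompose $\omega=\int\omega'\,d\nu(\omega')$ into $2\Z^2$-ergodic states. The periodic ground-states are exactly the periodic states of minimal energy density \cite[Section~6.2.7]{BrRo}, so almost every $\omega'$ is a ground-state. By ergodicity, letting $Z\uparrow\Z^2$ gives $\int|\omega'(\cO)|^2\,d\nu\ge1/2$. Hence some periodic ground-state has $\omega'(\cO)\ne0$. Its periodicity implies $\omega'(g(\cO))=\chi(g)\,\omega'(\cO)$ for $g\in\mathsf S$.

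For odd $m$, the four numbers $i^{ma}\omega'(\cO)$ are distinct, and $\chi(\sigma)=-1$. This proves~2. For $m\equiv2\pmod4$ we have $\chi(\rho)=-1$ and $\chi(\rho^2)=1$. The states $\frac12(\omega'+\omega'\circ\rho^2)$ and its image under $\rho$ then prove~3.
\end{proof}

\section*{Postscript -- the full prediction}

For one-row representations the prediction of \cite{Hal,RS2} goes beyond Theorem~\ref{thm:main}. There should be exactly $4,2,4,1$ periodic pure ground-states, all gapped, as soon as N\'eel order is absent. This remains open. Large $n$ enters our argument through the existence of a local height function in the dimer limit. At fixed $n$ the height gradient would be only quasi-local, and the constants of Theorem~\ref{thm:stiff} grow too fast with the size of the observable to control its tails. A gap would also require showing that the phase $\Phi$ is pinned to finitely many values. The proof above works whether or not it is, and so does not distinguish columnar from plaquette order.

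\end{document}
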